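\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{\bf Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\M}{\mathscr{M}}
\newcommand{\TF}{\mathrm{TF}}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\HOM}{\mathscr{H}om}
\newcommand{\EXT}{\mathscr{E}xt}
\newcommand{\vir}{\mathrm{vir}}

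\begin{document}

\title[A Cohen--Macaulay sheaf on Quot schemes of planar curves]{A self-dual Cohen--Macaulay sheaf on Quot schemes of planar curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $C$ be a reduced complex projective curve with planar singularities.
We show that, in every rank, the stack of torsion-free sheaves on $C$ carries a canonical maximal Cohen--Macaulay sheaf of generic rank one, which is self-dual up to a line bundle and flat in families of curves.
More generally, we extend Arinkin's Cohen--Macaulay Poincar\'e sheaf to all ranks, without using the $n!$ theorem.
Quot schemes of large degree on an integral $C$ inherit such a sheaf, and Quot schemes of any degree acquire deformation invariant virtual classes.
\end{abstract}

\maketitle

\section{Introduction}

By a \emph{planar curve} we mean a reduced connected projective curve $C$ over $\C$ whose Zariski tangent spaces have dimension at most two. Stable curves are examples. Write $g$ for the arithmetic genus. A coherent sheaf $F$ has rank $k$ if it has rank $k$ at every generic point of $C$, and then $\deg F:=\chi(F)-k(1-g)$. Fix a vector bundle $E$ of rank $r$ and degree $e$. For $0\leqslant k<r$, its quotients of rank $k$ and degree $d$ form a projective scheme $Q_{k,d}(E)$, of expected dimension
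\[
\nu:=dr-ke+k(r-k)(1-g).
\]
Put $s=r-k$. Taking kernels gives a map
\[
\kappa:Q_{k,d}(E)\longrightarrow \TF_s(C)
\]
to the stack of torsion-free sheaves of rank $s$. The vector bundles form an open substack $\Bun_s(C)$.

For smooth $C$ these Quot schemes are well understood. When $d\gg0$ they are irreducible local complete intersections of dimension $\nu$; see \cite{BDW96}, \cite{PR03} and \cite{GS24}. In any degree they have a virtual fundamental class, whose intersection numbers are given by the Vafa--Intriligator formula \cite{MO07a}.

For nodal curves, Goller \cite{Gol19} developed an intersection theory when $E$ is very general, and Rasul \cite{Ras24} proved irreducibility for $d\gg0$ when $C$ is integral and not rational. Rasul asks what happens on other integral curves, what singularities the Quot schemes have, and whether a virtual class exists. Recently Debnath \cite{Deb26} counted the points of finite Quot schemes of general bundles on curves with one ADE singularity, and in rank two on planar curves.

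The difficulty in these questions lies in the singularities of $\TF_s(C)$. In rank one there are two basic theorems. The compactified Jacobian of an integral planar curve is an integral local complete intersection, and varies flatly with the curve \cite{AIK77}. The Poincar\'e bundle extends to a flat family of maximal Cohen--Macaulay sheaves on it. The second result is due to Arinkin \cite[Theorem A]{Ari13}, and was extended to reduced curves in \cite{MRV19}. Its proof rests on Haiman's $n!$ theorem \cite{Hai01}.

In higher rank, Rego \cite{Reg82} proved that vector bundles are dense in $\TF_s(C)$ for integral planar $C$. At a node there is an explicit Cohen--Macaulay local model \cite{Fal96}, which already fails to be Gorenstein in rank two. We know of no higher rank version of the two theorems above for general planar singularities. The purpose of this article is to prove one. The role of the structure sheaf is taken over by the pullback of the theta bundle of the Jacobian under the determinant, which is only a rational map on $\TF_s(C)$.

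For a flat family $G$ of sheaves on a family of curves $p$, put $\Theta(G):=(\det Rp_*G)^{-1}$. Let $\cS$ denote the universal sheaf, $j:\Bun_s\to\TF_s$ the inclusion, and $\D$ the dual with values in the canonical sheaf.

\begin{theorem}[Theorem \ref{thm main}]\label{intro main}
Let $s\geqslant1$. To every family $\cC\to T$ of planar curves, and every flat family $L$ of torsion-free sheaves of rank one on it, one can attach a coherent sheaf $\M_L$ on $\TF_s(\cC/T)$ with the following properties.
\begin{enumerate}[\rm(i)]
\item Its restriction to $\Bun_s(\cC/T)$ is the line bundle $\Theta(\det\cS\otimes L)$.
\item It is flat over $T$, commutes with arbitrary base change, and is maximal Cohen--Macaulay on every fibre.
\item If $T$ is a smooth variety and the general fibre of $\cC$ is smooth, then $\M_L=j_*\Theta(\det\cS\otimes L)$.
\item If $T$ is a point, then on each chart of Section \ref{sec prelim} the sheaves $\D\M_L$ and $\M_{L^\vee}$ differ by a line bundle.
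\end{enumerate}
\end{theorem}

In particular $\M:=\M_{\cO}$ is self-dual up to a line bundle. If $s=1$ and $L$ is the universal sheaf over the compactified Jacobian, then $\M_L$ is a line bundle twist of the dual of the Poincar\'e sheaf. So the theorem contains Arinkin's result, with a proof that does not use the $n!$ theorem. For Quot schemes we obtain the following.

\begin{theorem}[Theorems \ref{thm virtual} and \ref{thm large}]\label{intro quot}
Let $E$ be a vector bundle on a planar curve $C$.
\begin{enumerate}[\rm(i)]
\item For every $d$ there are classes $[Q]^{\vir}\in A_\nu(Q)$ and $\M^{\vir}\in G_0(Q)$ on $Q=Q_{k,d}(E)$ which are invariant under deformations of $(C,E)$. For smooth $C$ they are the virtual class of \cite{MO07a} and $\cO^{\vir}\otimes\Theta(\det\cS)$.
\item If $C$ is integral and $d\gg0$, then $Q$ is irreducible and generically smooth of dimension $\nu$. The class $\M^{\vir}$ is represented by the maximal Cohen--Macaulay sheaf $\kappa^*\M$. This sheaf has generic rank one, is self-dual up to a line bundle, and is flat in every deformation of $(C,E)$.
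\end{enumerate}
\end{theorem}

We also obtain the Verlinde formula, as an Euler characteristic, on integral planar curves (Corollary \ref{cor verlinde}). We do not assert that the structure sheaf of $Q$ or of $\TF_s(C)$ is reduced or Cohen--Macaulay. Nor do we treat non-planar curves, for which line bundles already fail to be dense in rank one \cite{KK81}.

Here is the idea of the proof of Theorem \ref{intro main}. We work on an open subset $X$ of a Quot scheme, with locally free locus $X^\circ$, and show that $\M_L$ is free over a Noether normalization of $X$.
\begin{enumerate}[(a)]
\item We choose a quasi-finite map $\pi$ from $X$ to affine space, built from the positions of the subsheaf at finitely many smooth points of the curve. This map has a Bezoutian: a section on $X^\circ\times X^\circ$ which is the Jacobian of $\pi$ on the diagonal and vanishes at pairs of distinct points of a fibre. It lies in the line bundle $\Theta(\cS_1^\vee\otimes\cF_2)$, where $\cF$ is the universal quotient.
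\item This line bundle is not an exterior product. It becomes one after we multiply the Bezoutian by an abelian theta function of $\det\cS_1\otimes\det\cS_2^{-1}$ with no zeros on the diagonal. This step singles out $\M_L$.
\item Expanding the product as a sum of decomposable tensors, we show that a trace pairing is perfect. Traces only need to be regular in codimension one on the total space of a smoothing. So we never have to describe a sheaf which is not locally free.
\end{enumerate}
The use of Bezoutians to produce dual bases for a trace form is classical; see \cite{SS75}. The cancellation in (b) is the one found by Marian and Oprea on smooth curves \cite[Lemma 1]{MO07b}. The diagonal shape of the theta pairing on a finite Quot scheme is the key step in their proof of strange duality and in Belkale's \cite{Bel08}. The statement of Theorem \ref{intro main} was suggested by Arinkin's theorem and by Ginzburg's Cohen--Macaulay sheaf on the commuting variety \cite{Gin12}, but neither is used in the proof.

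Section \ref{sec prelim} collects what we need about charts and determinant line bundles. Step (c) is a general criterion, proved in Section \ref{sec criterion}. Steps (a) and (b) occupy Section \ref{sec diagonal}, and Section \ref{sec main} completes the proof of Theorem \ref{intro main}. The two parts of Theorem \ref{intro quot} are proved in Sections \ref{sec virtual} and \ref{sec large}.

\section{Preliminaries}\label{sec prelim}

Schemes are separated and of finite type over $\C$, and points are closed points. We write $G_0$ for the Grothendieck group of coherent sheaves. A coherent sheaf $M$ on an equidimensional scheme $X$ is \emph{maximal Cohen--Macaulay} if all its stalks are non-zero and of depth $\dim X$. This condition is local in the smooth topology. Put $\D M=\HOM(M,\omega_X)$, where $\omega_X$ is the lowest cohomology sheaf of the dualizing complex. We use three standard facts about a maximal Cohen--Macaulay sheaf $M$; see \cite{BH93} and \cite[Section 2]{Ari13}.
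\begin{enumerate}[(CM1)]
\item If $j$ is an open immersion whose complement has codimension at least two, then $M=j_*j^*M$.
\item The sheaf $\D M$ is maximal Cohen--Macaulay.
\item Let $\sigma$ be a section of a vector bundle $\cE$ whose zero scheme $Z$ has dimension $\dim X-\operatorname{rank}\cE$. Then $\sigma$ is locally an $M$-regular sequence, $M|_Z$ is maximal Cohen--Macaulay, and $\D(M|_Z)\cong(\D M)|_Z\otimes\det\cE$.
\end{enumerate}

A \emph{family of planar curves} is a flat projective morphism $p:\cC\to T$ whose fibres are planar curves. We take $T$ connected, and also write $p$ for its base changes. We call it a \emph{smoothing family} if $T$ is smooth and the general fibre is smooth. To \emph{shrink} $T$ around a point is to replace it by a connected \'etale neighbourhood of that point.

A flat family of torsion-free sheaves is locally free on the smooth locus of $p$. Hence having rank $s$ is an open and closed condition on the parameter space. The stack $\TF_s(\cC/T)$ is open in the stack of coherent sheaves, and $\Bun_s(\cC/T)$ is smooth over $T$ of relative dimension $s^2(g-1)$.

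Planar curves are Gorenstein. Let $\omega$ be the relative dualizing line bundle. Torsion-free sheaves on the fibres are reflexive. For a flat family $G$ of them, $G^\vee$ is flat and commutes with base change, and $\EXT^i(G,\cO)=0$ for $i>0$ \cite[Theorem 1.10]{AK80}. So relative duality gives
\begin{equation}\label{eq serre}
\Theta(G^\vee\otimes\omega)\cong\Theta(G).
\end{equation}
If the members of a flat family $G$ have Euler characteristic zero, then $Rp_*G$ is locally given by a square matrix. Its determinant is a section $\theta(G)$ of $\Theta(G)$, which vanishes exactly at the members with non-zero cohomology.

Fix $s$, a degree, and a vector bundle $V$ on $\cC$. Let $A(V)$ be the open subscheme of the relative Quot scheme which parametrizes the subsheaves $S\subset V_t$ of rank $s$ and the given degree with $\Ext^1(S,V_t)=0$. We call it a \emph{chart}, and write
\[
0\to\cS\to V\to\cF\to0
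\]
for its universal sequence. For an open subset $X$ of a chart, $X^\circ\subset X$ denotes the locus where $S$ is locally free.

\begin{lemma}\label{lem chart}
\begin{enumerate}[\rm(i)]
\item On the open substack of $\TF_s(\cC/T)$ where $\Ext^1(S,V_t)=0$, the sheaf $p_*\HOM(\cS,V)$ is a vector bundle and commutes with base change. The chart $A(V)$ is open in its total space, and so is smooth over $\TF_s(\cC/T)$.
\item Every point of $\TF_s(\cC/T)$ is the image of a point $[S\subset V_t]$ of some chart for which $V_t/S$ is torsion-free.
\end{enumerate}
\end{lemma}
\begin{proof}
By relative duality, $Rp_*R\HOM(\cS,V)$ is the dual of $Rp_*(\cS\otimes V^\vee\otimes\omega)[1]$. It is therefore perfect of amplitude $[0,1]$ and commutes with base change. A map $\cS\to V$ is a point of the Quot scheme exactly when it is fibrewise injective, which is an open condition. This proves (i).

For (ii), take $m\gg0$ and a surjection $\cO(-m)^{\oplus N}\to S^\vee$ with kernel $K$. Its dual embeds $S$ in $\cO(m)^{\oplus N}$ with quotient contained in $K^\vee$. Moreover $\Ext^1(S,\cO(m))$ is dual to $H^0(S\otimes\omega(-m))=0$.
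\end{proof}

An integral planar curve lies on a smooth surface \cite{AK79}, so Rego's theorem applies to it.

\begin{theorem}[\cite{Reg82}]\label{thm rego}
Let $C$ be an integral planar curve. Then $Q_{0,d}(\cO_C^{\oplus s})$ is irreducible, of dimension $sd$, for all $s\geqslant1$ and $d\geqslant0$.
\end{theorem}

Any two torsion-free sheaves of rank $s$ and the same degree embed in $\cO(m)^{\oplus s}$ for $m\gg0$. So for integral $C$ the part of $\TF_s(C)$ of each degree is irreducible, and vector bundles are dense in it. Density is a local property, and thus extends to reducible curves.

\begin{lemma}\label{lem dense}
For every planar curve $C$, the substack $\Bun_s(C)$ is dense in $\TF_s(C)$.
\end{lemma}
\begin{proof}
Let $S$ be a point of $\TF_s(C)$, and let $R$ be a hull for its deformations. For each singular point $x$, let $R_x$ be a hull for the deformations of the $\widehat\cO_{C,x}$-module $\widehat S_x$. The map $R_x\to R$ is formally smooth, because $H^1(\EXT^1(S,S))=H^2(\HOM(S,S))=0$; compare \cite[Section A]{FGS99}. In particular it is faithfully flat.

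Let $Z_x\subset\operatorname{Spec}R_x$ be the closed set where the fibre at $x$ of the deformed module has dimension greater than $s$. The sheaves which are not locally free form the union of the preimages of the $Z_x$. So vector bundles are dense near $S$ if and only if each $Z_x$ is nowhere dense. This condition on $Z_x$ depends only on the pair $(\widehat\cO_{C,x},\widehat S_x)$.

By finite determinacy and Bertini's theorem, $\widehat\cO_{C,x}$ is a completed local ring of an integral curve in $\mathbb P^2$. The module $\widehat S_x$ embeds with finite colength in a free module of rank $s$, so it comes from a torsion-free sheaf on that curve. The integral case now shows that $Z_x$ is nowhere dense.
\end{proof}

\begin{corollary}\label{cor codim}
Let $X$ be open in a chart. The non-empty fibres of $X\to T$ are equidimensional of a common dimension $n$. The subset $X^\circ$ is smooth over $T$ and dense in every fibre. For a smoothing family,
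\[
\dim(X\setminus X^\circ)\leqslant n+\dim T-2.
\]
\end{corollary}
\begin{proof}
The first two assertions follow from Lemmas \ref{lem chart} and \ref{lem dense}. The set $X\setminus X^\circ$ has fibres of dimension less than $n$, and lies over the locus of singular curves.
\end{proof}

When the base is smooth, $\Theta$ extends to a homomorphism from $G_0(\cC)$ to the Picard group of the base. The next lemma is a form of the formula for the Deligne pairing.

\begin{lemma}\label{lem pairing}
Let $p:\cC\to Y$ be a family of planar curves over a smooth variety. Let $G,G'$ be vector bundles on $\cC$ of ranks $a,a'$, and let $L$ be a flat family of torsion-free sheaves of rank one. Then in $\operatorname{Pic}(Y)$,
\[
\Theta\bigl((G-a)(G'-a')L\bigr)=-p_*\bigl(c_1(G)\,c_1(G')\cap[\cC]\bigr).
\]
\end{lemma}
\begin{proof}
Filter $G_0$ by the dimension of supports. The map $\varphi:A_i\to\mathrm{gr}_iG_0$ sending $[W]$ to $[\cO_W]$ is surjective and commutes with proper push-forward \cite[Example 15.1.5]{Ful98}. We claim that multiplication by $G-a$ lowers the filtration by one, and that
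\[
(G-a)\cdot\varphi(\alpha)=\varphi(c_1(G)\cap\alpha).
\]
Let $W\subset\cC$ be a subvariety and choose a rational trivialization of $G|_W$. If $K=G|_W\cap\cO_W^{\oplus a}$, then $(G-a)[\cO_W]=[G|_W/K]-[\cO_W^{\oplus a}/K]$. The multiplicity of this difference along a prime divisor of $W$ is the order of the determinant of the trivialization \cite[Lemma A.2.6]{Ful98}. This proves the claim.

The class of $L$ in the top graded piece is $\varphi([\cC])$. Hence $Rp_*((G-a)(G'-a')L)$ is supported in codimension one, with leading term $\varphi(p_*(c_1(G)c_1(G')\cap[\cC]))$. On the smooth variety $Y$ we have $\det\cO_W=\cO(W)$ for a prime divisor $W$, and sheaves supported in codimension two have trivial determinant. The lemma follows.
\end{proof}

\section{A criterion for the Cohen--Macaulay property}\label{sec criterion}

This section does not involve curves. Let $T$ be a smooth variety, and let $X\to T$ be a morphism whose non-empty fibres are equidimensional of dimension $n$. Let $j:X^\circ\to X$ be an open subscheme which is smooth over $T$, is dense in every fibre, and satisfies
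\[
\dim(X\setminus X^\circ)\leqslant n+\dim T-2.
\]

\begin{proposition}\label{prop criterion}
Let $\pi:X\to\mathbb A^n\times T$ be a $T$-morphism which is quasi-finite at a point $z_0$. Let $\cL,\cL'$ be line bundles on $X^\circ$. Suppose that there is a section
\[
\vartheta\in H^0(X^\circ\times_TX^\circ,\cL\boxtimes\cL')
\]
with the following two properties.
\begin{enumerate}[\rm(a)]
\item If $z\neq z'$ and $\pi(z)=\pi(z')$, then $\vartheta(z,z')=0$.
\item The restriction $\vartheta_\Delta$ of $\vartheta$ to the diagonal has the same zero scheme as the Jacobian determinant of $\pi|_{X^\circ}$.
\end{enumerate}
Then $j_*\cL$ is coherent and maximal Cohen--Macaulay in a neighbourhood of $z_0$.
\end{proposition}

\begin{proof}
The formation of $j_*\cL$ commutes with flat base change, so the assertion is \'etale local. Let $t_0\in T$ be the image of $z_0$. A subscript $0$ on a $T$-scheme denotes its fibre over $t_0$.

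\smallskip\noindent
\emph{Step 1: sections.} By the K\"unneth formula over $\C$, we can write
\begin{equation}\label{eq kunneth}
\vartheta|_{X_0^\circ\times X_0^\circ}=\sum_{i=1}^Nu_i\boxtimes v_i,
\qquad u_i\in H^0(X_0^\circ,\cL),\quad v_i\in H^0(X_0^\circ,\cL').
\end{equation}
Take $N$ minimal, so that the $u_i$ are linearly independent, and so are the $v_i$. Since $X_0^\circ$ is reduced, the vectors $(v_1(z),\dots,v_N(z))$ for $z\in X_0^\circ$ span $\C^N$. Thus each $u_i$ is a linear combination of finitely many sections $\vartheta(\,\cdot\,,z)$. Likewise each $v_i$ is a combination of sections $\vartheta(z,\,\cdot\,)$.

As $X^\circ\to T$ is smooth, we can shrink $T$ so that these finitely many points extend to sections $T\to X^\circ$, along which $\cL$ and $\cL'$ are trivial. Evaluating $\vartheta$ along these sections extends the $u_i$ and $v_i$ to all of $X^\circ$. We use the same letters for the extensions. Identity \eqref{eq kunneth} will only be used over $t_0$.

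\smallskip\noindent
\emph{Step 2: a finite map.} By \cite[Tag 02LK]{Stk}, there are a connected affine \'etale neighbourhood $(B,b_0)$ of $\pi(z_0)$ and an open subscheme
\[
Z\subset X\times_{\mathbb A^n\times T}B
\]
which contains $(z_0,b_0)$ and is finite over $B$. We may assume that the smooth scheme $B_0$ is connected. Write $\pi:Z\to B$ again for the projection, let $Z^\circ$ be the preimage of $X^\circ$, and put
\[
B^\circ:=B\setminus\pi(Z\setminus Z^\circ).
\]
The complement of $B^\circ$ has codimension at least two in $B$. Also $B^\circ$ meets $B_0$, because $Z_0\setminus Z_0^\circ$ has dimension less than $n$.

Over $B^\circ$, the map $\pi$ is a finite map between smooth schemes of the same pure dimension. So it is flat there, of some degree $\mu$. By generic smoothness applied to $Z_0^\circ\to B_0$, there is a dense open subset $U\subset B_0\cap B^\circ$ over whose points $\pi$ is \'etale.

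\smallskip\noindent
\emph{Step 3: the trace pairing.} Put $R=H^0(B,\cO)$, $M=H^0(Z^\circ,\cL)$ and $M'=H^0(Z^\circ,\cL')$. Every component of $Z^\circ$ dominates $B$, so $M$ is a torsion-free $R$-module of rank $\mu$. For $u\in M$ and $v\in M'$ define
\[
\langle u,v\rangle:=\operatorname{Tr}_\pi\bigl(uv/\vartheta_\Delta\bigr).
\]
By (b), the poles of the rational function $uv/\vartheta_\Delta$ on $Z^\circ$ are bounded by the ramification divisor. Dedekind's theorem on the different shows that its trace is regular on $B^\circ$. Since $B$ is smooth and $B\setminus B^\circ$ has codimension at least two, $\langle u,v\rangle\in R$.

\smallskip\noindent
\emph{Step 4: an idempotent.} Consider the $N\times N$ matrix $P=(\langle u_i,v_l\rangle)$ over $R$. Let $b\in U$, let $z_1,\dots,z_\mu$ be the points over it, and trivialize $\cL$ and $\cL'$ at these points. Define an $N\times\mu$ matrix $\Phi$ and a $\mu\times N$ matrix $\Psi$ by
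\[
\Phi_{i\alpha}=u_i(z_\alpha),\qquad \Psi_{\alpha l}=v_l(z_\alpha)/\vartheta(z_\alpha,z_\alpha).
\]
The trace at $b$ is the sum over the fibre, so $P(b)=\Phi\Psi$. The points $z_\alpha$ have distinct images in $X$. Hence \eqref{eq kunneth} and (a) give
\[
(\Psi\Phi)_{\alpha\beta}=\vartheta(z_\beta,z_\alpha)/\vartheta(z_\alpha,z_\alpha)=\delta_{\alpha\beta}.
\]
Therefore $P(b)^2=P(b)$ and $\operatorname{tr}P(b)=\mu$. Since $U$ is dense in $B_0$, both equations hold at $b_0$. Thus $P(b_0)$ has rank $\mu$.

After replacing $B$ by an affine neighbourhood of $b_0$, some $\mu\times\mu$ minor of $P$ is a unit. If $l_1,\dots,l_\mu$ are its columns, the map
\[
M\longrightarrow R^{\oplus\mu},\qquad u\longmapsto\bigl(\langle u,v_{l_1}\rangle,\dots,\langle u,v_{l_\mu}\rangle\bigr)
\]
is surjective. As $M$ is torsion-free of rank $\mu$, it is an isomorphism. Now $M$ is the module of sections of the pullback of $j_*\cL$ to the affine scheme $Z$. It is finite and free over the regular ring $R$, and its support contains the dense subset $Z^\circ$. So it is maximal Cohen--Macaulay.
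\end{proof}

\section{The diagonal of the Quot scheme}\label{sec diagonal}

In this section we construct the data needed for Proposition \ref{prop criterion}. Let $\cC\to T$ be a smoothing family, $L$ a flat family of torsion-free sheaves of rank one, and $A=A(V)$ a chart of relative dimension $n$. Over $A^\circ$ put $D=\det\cS$. On $A^\circ\times_TA^\circ$, the subscripts $1$ and $2$ denote pullback from the two factors.

For line bundles on $A^\circ$, write $\cL_1\sim\cL_2$ if $\cL_1\otimes\cL_2^{-1}$ extends to a line bundle on $A$. For every vector bundle $G$ on $\cC$ we have
\begin{equation}\label{eq extend}
\Theta(\cS\otimes G)\sim\cO,\qquad\Theta(\cS^\vee\otimes G)\sim\cO.
\end{equation}
The first relation holds because $\cS$ is flat over all of $A$, and the second follows from the first by \eqref{eq serre}.

\begin{lemma}\label{lem split}
\begin{enumerate}[\rm(i)]
\item For every line bundle $\xi$ on $\cC$, we have $\Theta(D\otimes L\otimes\xi)\sim\Theta(D\otimes L)$.
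\item There are line bundles $\cL\sim\Theta(D\otimes L)$ and $\cL'\sim\Theta(D\otimes L^\vee)$ such that, on $A^\circ\times_TA^\circ$,
\[
\Theta(\cS_1^\vee\otimes\cF_2)\otimes\Theta(D_1\otimes D_2^{-1}\otimes L)\cong\cL\boxtimes\cL'.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
We omit line bundles pulled back from $T$. By Lemma \ref{lem pairing},
\[
\Theta\bigl((D-1)(\xi-1)L\bigr)\cong\Theta\bigl((\cS-s)(\xi-1)\bigr).
\]
The left side is $\Theta(D\otimes L\otimes\xi)\otimes\Theta(D\otimes L)^{-1}$, and the right side extends to $A$ by \eqref{eq extend}. This proves (i).

For (ii), use $\cF_2=V-\cS_2$ in $G_0$ to write
\begin{align*}
\Theta(\cS_1^\vee\otimes\cF_2)&\cong\Theta\bigl((\cS_1^\vee-s)(\cS_2-s)\bigr)^{-1}\otimes\Theta\bigl(\cS_1^\vee(V-s)\bigr)\otimes\Theta(\cS_2)^{-s},\\
\Theta(D_1\otimes D_2^{-1}\otimes L)&\cong\Theta\bigl((D_1-1)(D_2^{-1}-1)L\bigr)\otimes\Theta(D_1\otimes L)\otimes\Theta(D_2^{-1}\otimes L).
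\end{align*}
We have $c_1(\cS_1^\vee)c_1(\cS_2)=c_1(D_1)c_1(D_2^{-1})$. So Lemma \ref{lem pairing}, applied on each component of the smooth scheme $A^\circ\times_TA^\circ$, shows that the first factors in the two lines cancel. We can therefore take
\[
\cL=\Theta(D\otimes L)\otimes\Theta\bigl(\cS^\vee(V-s)\bigr),\qquad
\cL'=\Theta(D^{-1}\otimes L)\otimes\Theta(\cS)^{-s}.
\]
Finally $\Theta(D^{-1}\otimes L)\cong\Theta(D\otimes L^\vee\otimes\omega)$ by \eqref{eq serre}. Now apply (i) and \eqref{eq extend}.
\end{proof}

\begin{lemma}\label{lem bezout}
Let $z_0=[S_0\subset V_{t_0}]$ be a point of $A$ such that $F_0=V_{t_0}/S_0$ is torsion-free. After shrinking $T$, there are an open neighbourhood $X$ of $z_0$, a $T$-morphism $\pi:X\to\mathbb A^n\times T$ which is quasi-finite at $z_0$, and a section
\[
\beta\in H^0\bigl(X^\circ\times_TX^\circ,\Theta(\cS_1^\vee\otimes\cF_2)\bigr)
\]
which satisfies conditions {\rm(a)} and {\rm(b)} of Proposition \ref{prop criterion}.
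\end{lemma}
\begin{proof}
We first construct $\pi$. For a smooth point $x$ of $\cC_{t_0}$, let $Y_x\subset A_{t_0}$ be the closed set of those $S$ for which $S|_x\to F_0|_x$ is zero. If $S$ lies in every $Y_x$, then $S\to F_0$ vanishes, as $F_0$ is torsion-free. So $S\subset S_0$, and $S=S_0$ because the ranks and degrees agree. By the noetherian property there are smooth points $x_1,\dots,x_m$ with
\begin{equation}\label{eq separate}
Y_{x_1}\cap\dots\cap Y_{x_m}=\{z_0\}.
\end{equation}

Shrink $T$ so that the $x_i$ extend to sections of the smooth locus of $p$. Choose trivializations $V|_{x_i}=\cO^{\oplus s}\oplus\cO^{\oplus q}$ in which $S_0|_{x_i}$ is the first summand. On a neighbourhood $X$ of $z_0$, the bundle $\cS|_{x_i}$ is the graph of a $q\times s$ matrix $w_i$ of regular functions. The map $(y,y')\mapsto y'-w_iy$ identifies $\cF|_{x_i}$ with $\cO^{\oplus q}$. Together these matrices give a morphism
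\[
w:X\longrightarrow W:=\Hom(\C^s,\C^q)^{\oplus m}.
\]
By \eqref{eq separate}, the entries of $w$ generate an ideal which is primary to the maximal ideal in the $n$-dimensional local ring $\cO_{X_{t_0},z_0}$. So for a general linear map $\lambda:W\to\C^n$, the entries of $\lambda w$ form a system of parameters. Let $\pi$ be the $T$-morphism defined by $\lambda w$. It is quasi-finite at $z_0$.

Next we construct $\beta$. At a point $(z_1,z_2)$ of $X^\circ\times_TX^\circ$, the group $H^1(S_1^\vee\otimes F_2)$ is a quotient of $H^1(S_1^\vee\otimes V_t)=0$. Hence
\[
\cH:=p_*(\cS_1^\vee\otimes\cF_2)
\]
is a vector bundle which commutes with base change. Its restriction to the diagonal is the relative tangent bundle of $X^\circ$. By Riemann--Roch its rank is constant, and so equals $n$. Evaluation at the $x_i$, followed by $\lambda$, gives a map
\[
h:\cH\longrightarrow\bigoplus_i\HOM(\cS_1|_{x_i},\cF_2|_{x_i})=W\otimes\cO\longrightarrow\cO^{\oplus n}.
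\]
Let $\beta=\det h$. This is a section of $(\det\cH)^{-1}=\Theta(\cS_1^\vee\otimes\cF_2)$.

On the diagonal, evaluation at $x_i$ is the differential of the map $S\mapsto S|_{x_i}$ to the Grassmannian. So $h$ restricts to the relative differential of $\pi$, and (b) holds.

For (a), let $\psi$ be the section of $\cH$ given by $\cS_1\to V\to\cF_2$. Its value at $x_i$ is the matrix $w_i(z_1)-w_i(z_2)$. Thus
\[
h(\psi)=\lambda w(z_1)-\lambda w(z_2).
\]
If $z_1\neq z_2$, then $S_1\not\subset S_2$, so $\psi(z_1,z_2)\neq0$. If also $\pi(z_1)=\pi(z_2)$, this non-zero vector lies in the kernel of $h$. Hence $\beta(z_1,z_2)=0$.
\end{proof}

\section{The Cohen--Macaulay sheaf on the stack of torsion-free sheaves}\label{sec main}

We treat smoothing families first, and then pass to arbitrary families by base change.

\begin{proposition}\label{prop smoothing}
Let $\cC\to T$ be a smoothing family and $L$ a flat family of torsion-free sheaves of rank one. Then $j_*\Theta(\det\cS\otimes L)$ is a coherent maximal Cohen--Macaulay sheaf on $\TF_s(\cC/T)$. It is flat over $T$, with maximal Cohen--Macaulay fibres.
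\end{proposition}
\begin{proof}
By Lemma \ref{lem chart}, it suffices to work near a point $z_0$ of a chart whose quotient is torsion-free. Let $t_0$ be its image in $T$.

There is a line bundle $\xi$ on $\cC_{t_0}$ such that $L_{t_0}\otimes\xi$ has no cohomology. To find it, start with $\xi$ so ample that $H^1$ vanishes. If $H^0\neq0$, some section is non-zero at a smooth point $x$. Replacing $\xi$ by $\xi(-x)$ lowers $h^0$ by one and keeps $H^1=0$, and we repeat. Shrink $T$ so that $\xi$ extends to $\cC$ and $L_t\otimes\xi_t$ has no cohomology for any $t$.

Take $X$, $\pi$ and $\beta$ from Lemma \ref{lem bezout}. Since $D_1$ and $D_2$ have the same degree, we can form
\[
\vartheta:=\beta\cdot\theta(D_1\otimes D_2^{-1}\otimes L\otimes\xi).
\]
On the diagonal the second factor is $\theta(L\otimes\xi)$, which vanishes nowhere. So $\vartheta$ satisfies conditions (a) and (b) of Proposition \ref{prop criterion}. By Lemma \ref{lem split}, it is a section of $\cL\boxtimes\cL'$, where
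\[
\cL\sim\Theta(D\otimes L\otimes\xi)\sim\Theta(D\otimes L).
\]
The remaining hypotheses of Section \ref{sec criterion} hold by Corollary \ref{cor codim}. Hence $j_*\cL$ is coherent and maximal Cohen--Macaulay near $z_0$. By the projection formula, so is $j_*\Theta(D\otimes L)$.

The fibres of the chart have codimension $\dim T$. By (CM3), local coordinates on $T$ form a regular sequence on this sheaf. This gives flatness and the assertion about the fibres.
\end{proof}

\begin{theorem}\label{thm main}
For every family $\cC\to T$ of planar curves, every flat family $L$ of torsion-free sheaves of rank one, and every $s\geqslant1$, there is a coherent sheaf $\M_L$ on $\TF_s(\cC/T)$ with properties {\rm(i)--(iv)} of Theorem \ref{intro main}.
\end{theorem}
\begin{proof}
Let $\mathfrak P$ be the algebraic stack of pairs $(C,L)$, with $C$ a planar curve and $L$ torsion-free of rank one. Deformations of such a pair are unobstructed \cite[Section A]{FGS99}; see also \cite[Section 4]{MRV17}. So $\mathfrak P$ is smooth. The pairs with $C$ smooth are dense in it, because $L$ is a limit of line bundles by Lemma \ref{lem dense}, and a planar curve with a line bundle can be smoothed. Therefore $\mathfrak P$ has a smooth cover by bases of smoothing families.

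On the universal stack $\TF_s$ over $\mathfrak P$, consider $j_*\Theta(\det\cS\otimes L)$. By Proposition \ref{prop smoothing} it is coherent and flat over $\mathfrak P$, with maximal Cohen--Macaulay fibres. For any family, define $\M_L$ as its pullback under the classifying map $T\to\mathfrak P$. Then (i) and (ii) hold.

If $T$ is smooth, (ii) implies that $\M_L$ is maximal Cohen--Macaulay. So (iii) follows from (CM1) and Corollary \ref{cor codim}.

For (iv), let $V$ be a vector bundle on $C$. Place $(C,L)$ in a smoothing family over $(T,t_0)$. Shrink $T$ so that $V$ extends to $\cC$ and $t_0$ is cut out by $\dim T$ functions. Let $A$ be the resulting chart over $T$. Restricting Lemma \ref{lem split}(ii) to the diagonal gives
\[
\omega_{A^\circ}\sim\Theta(\cS^\vee\otimes\cF)\sim\Theta(D\otimes L)\otimes\Theta(D\otimes L^\vee).
\]
So there is a line bundle $\mathcal N$ on $A$ such that $\D\M_L$ and $\M_{L^\vee}\otimes\mathcal N$ are isomorphic on $A^\circ$. Both sheaves are maximal Cohen--Macaulay, the first by (CM2). By (CM1) they are isomorphic on $A$. Restricting to the fibre over $t_0$ and using (CM3) proves (iv).
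\end{proof}

Now let $C$ be integral of genus $g\geqslant2$, and let $\xi$ be a line bundle of degree $g-1$. Let $U_C(s)$ be the projective moduli space of semistable torsion-free sheaves of rank $s$ and degree zero. Let $\mathscr L_\ell$ be the direct image on $U_C(s)$ of the restriction of $\M_\xi\otimes\Theta(\cS\otimes\xi)^{\ell}$ to the semistable locus. Scalar automorphisms act trivially on this sheaf. So $\mathscr L_\ell$ is maximal Cohen--Macaulay of generic rank one on the stable locus.

\begin{corollary}\label{cor verlinde}
For every $\ell\geqslant1$,
\[
\chi(U_C(s),\mathscr L_\ell)=\sum_{\substack{I\subset\{1,\dots,s+\ell\}\\|I|=s}}\ \prod_{a\in I,\ b\notin I}\Bigl|2\sin\frac{\pi(a-b)}{s+\ell}\Bigr|^{g-1}.
\]
\end{corollary}
\begin{proof}
Place $(C,\xi)$ in a smoothing family with integral fibres. The relative moduli space is a GIT quotient by a reductive group, and is projective over $T$ \cite{Sim94}. In characteristic zero, invariants form a direct summand and commute with base change. So, by Theorem \ref{thm main}, the sheaves $\mathscr L_\ell$ form a flat family, and their Euler characteristic is constant. On a smooth fibre, $\mathscr L_\ell$ is the line bundle $\Theta_{s,\xi}^\ell\otimes\det^*\Theta_{1,\xi}$ of \cite{MO07b}. Its Euler characteristic is the stated number, by \cite[Proposition 1 and the proof of Corollary 1]{MO07b}.
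\end{proof}

\section{Virtual classes on the Quot scheme}\label{sec virtual}

On a singular curve the complex $R\Hom(S,F)$ can be unbounded, so the obstruction theory of \cite{MO07a} is not perfect. We work relative to the stack of kernels, as is done with vector bundles in \cite{MOP11}. Following \cite[Theorem 2]{MO07a}, we realize the Quot scheme as a zero locus in a larger one.

Let $E$ be a vector bundle on a family $\cC\to T$, and let $Q$ be the relative Quot scheme $Q_{k,d}(E)$. Choose an exact sequence of vector bundles
\begin{equation}\label{eq presentation}
0\to E\to V\to V'\to0
\end{equation}
such that $\Ext^1(S,V_t)=0$ for every kernel $S$ occurring in $Q$. Locally on $T$, or globally if $T$ is quasi-projective, one can take $V=\cO(m)^{\oplus N}$ with $m\gg0$.

Let $A=A(V)$ be the chart of subsheaves of rank $s=r-k$ and degree $e-d$. At its points $\Ext^1(S,V'_t)=0$, since $\Ext^2(S,E_t)=0$. So $\cE:=p_*\HOM(\cS,V')$ is a vector bundle on $A$. The map $\cS\to V\to V'$ is a section $\sigma$ of $\cE$, and its zero scheme is $Q$. By Riemann--Roch,
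\begin{equation}\label{eq vdim}
\dim A_t-\operatorname{rank}\cE=s^2(g-1)+\bigl(se-r(e-d)+rs(1-g)\bigr)=\nu.
\end{equation}
As $A_t$ is equidimensional, every component of $Q_t$ has dimension at least $\nu$.

When $T$ is a point or a smooth curve, define
\[
[Q]^{\vir}:=\sigma^![A]\in A_{\nu+\dim T}(Q),\qquad
\M^{\vir}:=\sum_i(-1)^i\bigl[H_i(\sigma;\M|_A)\bigr]\in G_0(Q).
\]
Here $\sigma^![A]$ is the localized top Chern class \cite[Section 14.1]{Ful98}, and $H_i$ denotes Koszul homology.

\begin{lemma}
These classes do not depend on the choice of \eqref{eq presentation}.
\end{lemma}
\begin{proof}
Given two choices $V_1$ and $V_2$, it suffices to compare $V_1$ with the diagonal embedding $E\subset V=V_1\oplus V_2$. Let $A_1\subset A(V_1)$ be the neighbourhood of $Q$ on which $\Ext^1(S,V_{2,t})=0$. The total space of the bundle $\mathcal G=p_*\HOM(\cS,V_2)$ over $A_1$ is a neighbourhood of $Q$ in $A(V)$. On it there is an exact sequence
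\[
0\to\mathcal G\to\cE\to\cE_1\to0
\]
which takes $\sigma$ to the pullback of $\sigma_1$. The zero scheme of this pullback is the total space of $\mathcal G|_Q$. There $\sigma$ is the difference between the tautological section of $\mathcal G$ and the section given by $\cS\subset E\subset V_2$.

Both constructions are multiplicative in such an exact sequence, and commute with flat pullback. So the classes for $V$ are obtained by pulling back those for $V_1$ to the vector bundle $\mathcal G|_Q$ and intersecting with a section. These two operations are inverse to each other.
\end{proof}

\begin{theorem}\label{thm virtual}
\begin{enumerate}[\rm(i)]
\item For a smooth curve $C$, the class $[Q]^{\vir}$ is that of \cite{MO07a}, and $\M^{\vir}=\cO^{\vir}\otimes\Theta(\det\cS)$.
\item If $T$ is a smooth curve, the Gysin restrictions of $[Q]^{\vir}$ and $\M^{\vir}$ to each fibre $Q_t$ are the corresponding classes of $Q_t$.
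\item Let $T$ be arbitrary and suppose that $\dim Q_t=\nu$. Then $\kappa^*\M$ is flat over $T$ along $Q_t$. Its restriction to $Q_t$ is maximal Cohen--Macaulay, is self-dual up to a line bundle, and represents $\M^{\vir}$.
\end{enumerate}
\end{theorem}
\begin{proof}
In (i) the chart $A$ is smooth and $\M=\Theta(\det\cS)$. On $Q$, the sequence $0\to E/\cS\to V/\cS\to V'\to0$ identifies $T_A-\cE$ with $Rp_*(\cS^\vee\otimes E/\cS)$. This is the virtual tangent bundle of \cite{MO07a}, and it determines the virtual class of a projective scheme \cite{Sie04}. The Koszul complex of $\sigma$ defines $\cO^{\vir}$, which gives the second assertion.

For (ii), the map $A\to T$ is smooth on an open set which is dense in every fibre. So $[A]$ restricts to $[A_t]$, and the Gysin map commutes with $\sigma^!$. The Koszul complex of $\sigma$ with coefficients in $\M|_A$ consists of $T$-flat sheaves, by Theorem \ref{thm main}. Its derived restriction to $A_t$ is therefore the Koszul complex of the fibre.

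For (iii), apply (CM3) on $A_t$, using \eqref{eq vdim} and Theorem \ref{thm main}. This gives all the assertions about $Q_t$. Flatness holds because the quotient of a flat sheaf by a sequence which is regular on a fibre is flat along that fibre.
\end{proof}

By (ii), the virtual intersection numbers and Euler characteristics of classes defined on the total space $Q$ do not depend on $t$. Every pair $(C,E)$ can be smoothed. In particular, let $E$ be trivial and let $x$ be a smooth point of any planar curve $C$. Then the integrals over $[Q]^{\vir}$ of polynomials in the Chern classes of $\cS^\vee|_x$ are given by the Vafa--Intriligator formula of \cite{MO07a} in genus $g$.

\section{Quot schemes of large degree}\label{sec large}

In this section $C$ is an integral planar curve. To apply Theorem \ref{thm virtual}(iii), we need the Quot scheme to have the expected dimension. We begin with a rough version of the bound in \cite[Theorem 4.1]{PR03}.

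\begin{lemma}\label{lem bound}
Let $\mathcal B$ be a bounded family of coherent sheaves on $C$ of rank at most $\rho$. There is a constant $c$ such that $\dim Q_{k,d}(G)\leqslant\rho d+c$ for all $G\in\mathcal B$, all $k$ and all $d\geqslant0$.
\end{lemma}
\begin{proof}
First take $G=\cO^{\oplus\rho}$. A kernel $S$ of rank $a$ embeds in $\cO^{\oplus a}$, with colength $d$, under some coordinate projection. By Theorem \ref{thm rego}, these images form a family of dimension at most $ad$. Since $\dim\Ext^1(\cO^{\oplus a}/S,\cO)=d$, we have $\dim\Hom(S,\cO)\leqslant a+d$. Adding the other $\rho-a$ coordinates gives
\[
\dim Q_{\rho-a,d}(\cO^{\oplus\rho})\leqslant ad+(\rho-a)(a+d)\leqslant\rho d+\rho^2.
\]

Now let $G\in\mathcal B$ have torsion subsheaf $\tau$. The length of $\tau$ is bounded, and $G/\tau$ embeds in $\cO(m)^{\oplus\rho}$ for an $m$ independent of $G$. A subsheaf $S\subset G$ is determined by the intersection $\tau'=S\cap\tau$, the image $S''\subset G/\tau$, and a lift $S''\to G/\tau'$. The lifts form a torsor under $\Hom(S'',\tau/\tau')$.

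The number of generators of $S''$ at a point is at most $\rho$ times the multiplicity of that point. So $\tau'$ and the lift vary in families of bounded dimension. Finally, $S''(-m)\subset\cO^{\oplus\rho}$ has degree at least $-d-c'$, for a constant $c'$. The first case now gives the bound.
\end{proof}

\begin{theorem}\label{thm large}
Let $E$ be a vector bundle of rank $r$ on an integral planar curve $C$, and let $0\leqslant k<r$. For $d\gg0$, the scheme $Q=Q_{k,d}(E)$ is irreducible and generically smooth of dimension $\nu$. The sheaf $\kappa^*\M$ on $Q$ is maximal Cohen--Macaulay of generic rank one. It is self-dual up to a line bundle, represents $\M^{\vir}$, and is flat in every deformation of $(C,E)$.
\end{theorem}
\begin{proof}
The scheme $Q$ is non-empty for $d\gg0$, because any subsheaf of rank $s\geqslant1$ has subsheaves of every finite colength. Let $Y\subset Q$ be the closed subset where $\Ext^1(S,E)\neq0$.

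At a point of $Y$, Serre duality gives a non-zero map $\phi:E\otimes\omega^{-1}\to S\subset E$. So $E/S$ is a quotient of $\operatorname{coker}\phi$. These cokernels form a bounded family of sheaves of rank at most $r-1$. By Lemma \ref{lem bound},
\[
\dim Y\leqslant\dim\Hom(E\otimes\omega^{-1},E)+(r-1)d+c.
\]
This is less than $\nu$ for $d\gg0$. Every component of $Q$ has dimension at least $\nu$, so $Q\setminus Y=A(E)$ is dense in $Q$.

By Lemma \ref{lem chart}, $A(E)$ is open in a vector bundle over an open substack of the degree $e-d$ part of $\TF_s(C)$. That part is irreducible and generically smooth by Theorem \ref{thm rego}. Hence $Q$ is irreducible and generically smooth of dimension $\nu$, and its general kernel is locally free. The remaining assertions follow from Theorem \ref{thm virtual}(iii).
\end{proof}

\begin{remark}
No line bundle can take the place of $\M$ in Theorem \ref{intro main}, even for a curve with one node $x$. Let $S$ be a sheaf of rank two with $S_x\cong\mathfrak m_x^{\oplus2}$, and take a one-parameter smoothing with regular total space. By \cite{Fal96}, the stack $\TF_2(\cC/T)$ is smoothly equivalent at $S$ to the scheme of pairs of $2\times2$ matrices with $XY=YX=t\cdot\mathrm{Id}$. These equations say that $Y$ and the adjugate of $X$ are linearly dependent. So the scheme is the cone over the Segre embedding of $\mathbb P^1\times\mathbb P^3$, which is not Gorenstein, and neither is its fibre over $t=0$. An invertible sheaf that was maximal Cohen--Macaulay and self-dual up to a line bundle would force this fibre to be Gorenstein.
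\end{remark}

\end{document}
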